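\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\ot}{\otimes}
\newcommand{\hA}{\widehat A}
\newcommand{\hX}{\widehat X}
\newcommand{\oX}{\overline X}
\newcommand{\hh}{[\![\hbar]\!]}
\DeclareMathOperator{\CYB}{CYB}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\val}{val}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
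\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Quantum groups over current algebras]{Quantum groups over current algebras and their classification up to twisting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\fg$ be a simple complex Lie algebra and $X$ a smooth connected affine variety. We classify, up to Drinfeld twist, all formal Hopf algebra deformations of $U(\fg\ot\cO(X))$.

We show that the twisting class of a deformation is determined by a formal vector field on $X$. We then geometrize the associated $r$-matrix and obtain a Weierstrass cubic over $\bC\hh$, which tells us exactly which vector fields occur. Non-trivial classes exist only if $X$ is a rational curve, or if $X$ is a curve of genus one and $\fg\cong\fsl_n$. In both cases we list them all. For $\fg[x]$ they form three families, one of which consists of the Yangians.
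\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\fg$ be a finite-dimensional simple complex Lie algebra and $X$ a smooth connected complex affine variety of positive dimension. Put $A=\cO(X)$ and $R=\bC\hh$. A \emph{quantum group over} $\fg\ot A$ is a topologically free Hopf algebra $H$ over $R$ such that $H/\hbar H\cong U(\fg\ot A)$. The basic examples are the Yangian, for $X=\bA^1$, and the quantum loop algebra, for $X=\bC^\times$. Montaner, Stolin and Zelmanov \cite{MSZ} name the classification of quantum groups over $\fg[x]$ as a goal towards which their work is a step. In this paper we give such a classification, up to twisting, for every $X$.

Recall that a Drinfeld twist changes the coproduct of $H$ by conjugation and leaves its tensor category of modules unchanged. The classification problem therefore has two parts:
\begin{enumerate}
\item Find all twisting classes;
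\item Find all twists of one member of each class.
\end{enumerate}
Already for the class of the undeformed enveloping algebra, the second part contains the classification of constant skew-symmetric solutions of the classical Yang--Baxter equation (CYBE), which is regarded as hopeless \cite{BD}. We do not attempt it. We solve the first part completely.

The closest earlier results concern the first order in $\hbar$, that is, Lie bialgebra structures over a field. Those on $\fg[x]$ were classified in \cite{MSZ} and the topological ones on $\fg[\![x]\!]$ in \cite{MSZ,AMSZ}; for quasi-Lie bialgebras see \cite{AMS}. The twists of the standard structure on a loop algebra were found in \cite{AM}. On the quantum side, Drinfeld \cite{Dr85} characterized the Yangian as the unique \emph{graded} quantization of its Lie bialgebra, and deformations of $U(\fg)$ were classified over $\bC(\!(\hbar)\!)$ in \cite{KKPS}. Curves of arbitrary genus are known to give \emph{quasi}-Hopf algebras \cite{Dr89,ER}. To our knowledge, the Hopf deformations have not been classified for any $X$.

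The first order does not decide the question. By the theory of Etingof and Kazhdan, a quantum group corresponds to a cobracket over $R$. This cobracket is given by a solution of the CYBE,
\[
r(x,y)=\frac{\xi(y)\,\Omega}{x-y}+\text{regular terms},
\]
where $\Omega$ is the Casimir tensor and $\xi$ is a vector field depending on $\hbar$. It may happen that $\xi$ is divisible by a high power of $\hbar$ while the regular terms are not. Then no reduction of $r$ modulo $\hbar$ sees $\xi$.

Our tool is the key idea of \cite{AMSZ} and \cite{Ab}: the multipliers of a Lagrangian subalgebra of $\fg(\!(u)\!)$ are functions on a projective curve, and the Killing form forces this curve to have genus at most one. We apply it over the algebraic closure of $\bC(\!(\hbar)\!)$. It shows that the contraction of $r$ with itself is a Weierstrass function. Unlike $r$, this scalar function turns out to be integral after rescaling, and it maps $X$ to a cubic curve over $R$.

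To state the answer, let $X$ be a curve with smooth completion $\oX$, and let $\eta_0\ne0$ be a global vector field on $\oX$. We define its \emph{modulus} $\mu(\eta_0)$ as follows.
\begin{itemize}
\item If $\oX=\bP^1$ and $\eta_0=(a+bx+cx^2)\partial_x$, then $\mu(\eta_0)=b^2-4ac$.
\item If $\oX$ has genus one, then $\mu(\eta_0)$ is the unique pair $(g_2,g_3)$ for which $(\oX,\eta_0)$ is isomorphic to the cubic $Y^2=4T^3-g_2T-g_3$ with the vector field $Y\partial_T$.
\end{itemize}
A \emph{type} on $X$ is a triple $(k,\eta_0,\mu)$, where $k\ge0$ is an integer, $\eta_0$ is as above, and $\mu\in R$, respectively $\mu\in R^2$, reduces to $\mu(\eta_0)$ modulo $\hbar$. We require $\mu=0$ if $\eta_0$ has a double zero at a point of $\bP^1\setminus X$. The group $\Aut(X)$ acts on types by moving $\eta_0$.

\subsection{Structure of the paper}
In Section \ref{sec:quantum} we pass from quantum groups to Lie bialgebras over $R$ and check that this passage is bijective on twisting classes. In Section \ref{sec:rmatrices} we describe these Lie bialgebras by $r$-matrices. Each $r$-matrix has a residue, which is a vector field on $X$ with coefficients in $R$. We obtain the following reduction.

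\begin{maintheorem}\label{thm:A}
Twisting classes of quantum groups over $\fg\ot A$ are in bijection with the orbits of $\Aut_R(A\hh)$ on the set of residues of $r$-matrices on $X$. The residue $0$ corresponds to the class of $U(\fg\ot A)\hh$, which we call trivial.
\end{maintheorem}

In Section \ref{sec:realization} we construct $r$-matrices of all types. Section \ref{sec:classification} contains the main result.

\begin{maintheorem}\label{thm:B}
Suppose that $X$ is a curve of genus zero, or that $X$ is a curve of genus one and $\fg\cong\fsl_n$. Then the non-trivial twisting classes of quantum groups over $\fg\ot\cO(X)$ are in bijection with the $\Aut(X)$-orbits of types on $X$.

In all other cases, and in particular if $\dim X\ge2$, every quantum group over $\fg\ot\cO(X)$ is a twist of $U(\fg\ot\cO(X))\hh$.
\end{maintheorem}

For the affine line this reads as follows.

\begin{maincorollary}\label{cor:C}
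The twisting classes of quantum groups over $\fg[x]$ are represented, without repetition, by the residues
\[
0,\qquad \hbar^k\partial_x,\qquad \lambda x\partial_x,\qquad \hbar^k(x^2-d)\partial_x,
\]
where $k\ge0$, $\lambda\in R\setminus\{0\}$ and $d\in R$. The class of $\hbar^k\partial_x$ contains the Yangian with parameter $\hbar^{k+1}$. In particular, every quantization of the Yangian Lie bialgebra, graded or not, is a twist of the Yangian.
\end{maincorollary}

Both statements rest on Theorem \ref{thm:extension}, whose algebro-geometric proof occupies Section \ref{sec:proof}.

\section{Quantum groups and Lie bialgebras}\label{sec:quantum}

All $R$-modules in this section are topologically free, and tensor products over $R$ are $\hbar$-adically completed.

\subsection{Twists}
A \emph{twist} of a Hopf algebra $H$ over $R$ is a counital element $J\in H\ot H$, congruent to $1$ modulo $\hbar$, for which
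\[
\mathsf E(J):=(\Delta\ot1)(J)\,(J\ot1)-(1\ot\Delta)(J)\,(1\ot J)
\]
vanishes. The Hopf algebra $H^J$ has the coproduct $J^{-1}\Delta(\cdot)J$. A \emph{gauge transformation} replaces $J$ by $\Delta(z)^{-1}J(z\ot z)$ with $z\equiv1$ modulo $\hbar$. It does not change the isomorphism class of $H^J$.

Let $(L,\delta)$ be a Lie bialgebra over $R$. For $t\in\wedge^2L$ put $dt(a)=[a\ot1+1\ot a,t]$ and
\[
E(t):=\CYB(t)-\Alt((\delta\ot1)t).
\]
Here $\CYB(t)=[t^{12},t^{13}]+[t^{12},t^{23}]+[t^{13},t^{23}]$, and $\Alt$ is the sum over cyclic permutations. If $E(t)=0$, then $t$ is called a \emph{twist} of $\delta$, and $(L,\delta+dt)$ is again a Lie bialgebra.

Two Hopf algebras, or two Lie bialgebras, lie in the same \emph{twisting class} if one is isomorphic to a twist of the other.

\subsection{Quantization}
We use the following two results.

\begin{theorem}[\cite{EK,EH}]\label{thm:EK}
\begin{enumerate}
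\item There is an equivalence $U_\hbar$ from the category of Lie bialgebras over $R$ to the category of Hopf algebras over $R$ whose reduction modulo $\hbar$ is an enveloping algebra. The reduction of $U_\hbar(L,\delta)$ is $U(L/\hbar L)$. The structure maps are universal formulas in the bracket and $\hbar\delta$. They give the completed enveloping algebra for $\delta=0$, and the term of $\Delta-\Delta^{\mathrm{op}}$ of lowest degree in $\hbar\delta$ is $\hbar\delta$ on $L$.
\item For every twist $t$ of $\delta$ there is a twist
\[
J(t)=1+\tfrac12\hbar t+\sum_{n\ge2}\hbar^nJ_n
\]
of $U_\hbar(L,\delta)$ such that $U_\hbar(L,\delta)^{J(t)}\cong U_\hbar(L,\delta+dt)$. Each $J_n$ is a universal formula of total degree $n$ in $\delta$ and $t$.
\end{enumerate}
\end{theorem}

The word universal means that the formulas, and the identities they satisfy, hold in the prop of Lie bialgebras, respectively of Lie bialgebras with a twist. We also need the converse of (2), which follows by a standard obstruction argument.

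\begin{proposition}\label{prop:twists}
The functor $U_\hbar$ induces a bijection on twisting classes.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:EK} it is enough to show that every twist $J$ of $U_\hbar(L,\delta)$ is gauge equivalent to some $J(t)$.

Fix an expression for each $J_n$, so that $J(t)$ is defined for all $t\in\wedge^2L$. The element $\mathsf E(J(t))$ vanishes modulo the relation $E(t)=0$, which has degree two. Hence $\mathsf E(J(t))=\sum_{n\ge2}\hbar^n\mathsf E_n$, where each $\mathsf E_n$ is a sum of universal expressions having $E(t)$ among their inputs. The antisymmetrization of $\mathsf E_2$ is a non-zero multiple of $E(t)$. This is the formula for the classical limit of a twisted associator \cite{Dr89}.

Assume that
\begin{equation}\label{eq:induction}
E(t)\equiv0\pmod{\hbar^n},\qquad J\equiv J(t)\pmod{\hbar^{n+1}}.
\end{equation}
This holds for $n=0$ and $t=0$. Then $\mathsf E(J(t))\equiv0$ modulo $\hbar^{n+2}$. So the reduction of $\hbar^{-n-1}(J-J(t))$ is a $2$-cocycle in the cobar complex of $U(L/\hbar L)$. The cohomology of this complex is $\wedge(L/\hbar L)$. We can therefore apply a gauge transformation with $z\equiv1$ modulo $\hbar^{n+1}$, and change $t$ by an element of $\hbar^n\wedge^2L$, to achieve $J\equiv J(t)$ modulo $\hbar^{n+2}$. The first congruence in \eqref{eq:induction} is preserved.

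Since $\mathsf E(J)=0$, the reduction of $\hbar^{-n-2}\mathsf E(J(t))$ is now a coboundary. Antisymmetrization kills coboundaries, so $E(t)\equiv0$ modulo $\hbar^{n+1}$. Thus \eqref{eq:induction} holds for $n+1$. The successive corrections converge $\hbar$-adically.
\end{proof}

\section{Lie bialgebra structures and $r$-matrices}\label{sec:rmatrices}

Put $\hA=A\hh$. Let $\kappa$ be the Killing form of $\fg$ and $\Omega\in\fg\ot\fg$ the corresponding Casimir tensor.

\subsection{Deformations of the current algebra}
Rigidity of current algebras goes back to \cite{LR}. The proof below adapts that of \cite[Theorem 3.2]{AMSZ}.

\begin{lemma}\label{lem:rigid}
Let $L$ be a topologically free Lie algebra over $R$ with $L/\hbar L\cong\fg\ot A$. Then $L\cong\fg\ot\hA$.
\end{lemma}

\begin{proof}
By Whitehead's lemmas the subalgebra $\fg\ot1$ lifts to $L$, and each $L/\hbar^nL$ is a direct sum of adjoint $\fg$-modules. Hence $L=\fg\ot M$, where $M=\Hom_\fg(\fg,L)$ is topologically free and $M/\hbar M=A$.

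Suppose first that $\fg=\fsl_n$ with $n\ge3$. By \cite{BM,ABG}, $M$ is a unital alternative algebra and
\[
[a\ot f,b\ot g]=[a,b]\ot\tfrac12(fg+gf)+\bigl(ab+ba-\tfrac2n\tr(ab)\bigr)\ot\tfrac12[f,g].
\]
Let $M'\subseteq M$ be a subalgebra generated by two elements. It is associative by Artin's theorem. For $f,g\in M'$ the commutator of $a\ot f$ and $b\ot g$ in $\mathfrak{gl}_n(M')$ exceeds the bracket above by $\frac1n\tr(ab)\ot[f,g]$. Comparing the two Jacobi identities gives
\[
\tr(ab)\,c\ot[[f,g],h]+\text{cyclic permutations}=0
\]
for $a,b,c\in\fg$ and $f,g,h\in M'$. Taking $a,b,c$ linearly independent with $\tr(ab)\ne0$, we see that commutators are central in $M'$. Consequently $0=[f,[f,g^2]]=2[f,g]^2$. Since $A$ is reduced, $M$ has no non-zero element of square zero. So $M$ is commutative.

For the other simple Lie algebras $\Hom_\fg(\fg\ot\fg,\fg)$ is spanned by the bracket. In all cases, therefore, $[a\ot f,b\ot g]=[a,b]\ot fg$ for a commutative unital product on $M$. The Jacobi identity, applied to $a,b,c$ such that $[[a,b],c]$ and $[[b,c],a]$ are linearly independent, shows that this product is associative. Finally, $A$ is smooth, so its commutative deformation $M$ is isomorphic to $\hA$.
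\end{proof}

\subsection{Cobrackets}
We view elements of $(\fg\ot A)^{\ot2}$ as functions of $(x,y)\in X\times X$. For a rational function $r$ on $X\times X$ with values in $\fg\ot\fg$ we write
\[
dr(a)=[a(x)\ot1+1\ot a(y),\,r(x,y)].
\]
Let $\cO_j$ be the space of rational functions on $X\times X$ that are regular off the diagonal and, if $X$ is a curve, have a pole of order at most $j$ along it. If $\dim X\ge2$, then $\cO_j=\cO(X\times X)$ by normality. Put
\[
\mathcal P=\fg\ot\fg\ot\cO(X\times X)+\Omega\ot\cO_1.
\]

\begin{lemma}\label{lem:cocycles}
The map $r\mapsto dr$ is a bijection from $\mathcal P$ onto the space of $1$-cocycles of $\fg\ot A$ with values in $(\fg\ot A)^{\ot2}$.
\end{lemma}

\begin{proof}
For $r\in\mathcal P$ the function $dr(a)$ is regular, because $\Omega$ is invariant.

Conversely, let $\delta$ be a cocycle and $F=\bC(X\times X)$. Extend $\delta$ to an $F$-linear cocycle of $\fg\ot A\ot F$ with values in $V=\fg\ot\fg\ot F$. The two projections $X\times X\to X$ define distinct maximal ideals $\mathfrak m_x,\mathfrak m_y$ of $A\ot F$. The action on $V$ factors through the quotient $\fg_F\times\fg_F$ by the ideal $\fg\ot\mathfrak m_x\mathfrak m_y$.

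The abelianization of this ideal is $\fg\ot(\mathfrak m_x/\mathfrak m_x^2\oplus\mathfrak m_y/\mathfrak m_y^2)$. Each of the two summands is killed by one factor of $\fg_F\times\fg_F$, whereas $V$ is irreducible and both factors act on it non-trivially. So $\delta$ vanishes on the ideal. By Whitehead's lemma $\delta=dr$ for some $r\in V$, and $r$ is unique because $V$ has no invariants.

The regularity of $dr(a)$ for $a\in\fg$ shows that $r$ is regular modulo $F\Omega$. Moreover, for $f\in A$ we have
\begin{equation}\label{eq:symbol}
dr(fa)-f(y)\,dr(a)=(f(x)-f(y))\,[a(x)\ot1,r].
\end{equation}
Hence the coefficient of $\Omega$ becomes regular after multiplication by any element of the ideal of the diagonal. This means that $r\in\mathcal P$.
\end{proof}

An \emph{$r$-matrix on $X$} is a series $r\in\mathcal P\hh$ such that $r^{21}(y,x)=-r(x,y)$ and $\CYB(r)=0$. Its \emph{residue} is the $R$-linear derivation $\xi$ of $\hA$ defined by
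\[
\bigl((f(x)-f(y))\,r(x,y)\bigr)\big|_{x=y}=\xi(f)\,\Omega .
\]
The residue vanishes if and only if $r$ is regular. This is always so when $\dim X\ge2$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorem \ref{thm:EK}, Proposition \ref{prop:twists} and Lemma \ref{lem:rigid}, we have to find the twisting classes of Lie bialgebra structures $\delta$ on $\fg\ot\hA$.

Lemma \ref{lem:cocycles}, applied to each coefficient of $\delta$, gives $\delta=dr$ for a unique $r\in\mathcal P\hh$. By uniqueness, $\delta$ is skew-symmetric if and only if $r$ is. In that case the usual computation (see \cite[Section 5.1]{AMSZ}) gives
\[
\Alt\bigl((\delta\ot1)\delta(a)\bigr)=-[a(x)\ot1\ot1+1\ot a(y)\ot1+1\ot1\ot a(z),\,\CYB(r)].
\]
The module $\fg^{\ot3}\ot\bC(X^3)$ has no $(\fg\ot A)$-invariants, since $\fg\ot A\ot\bC(X^3)$ surjects onto three copies of $\fg\ot\bC(X^3)$. So the Lie bialgebra structures are exactly the maps $dr$ for $r$-matrices $r$.

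For regular skew-symmetric $t$ one has $\CYB(r+t)=\CYB(r)+E(t)$. Hence $dr'$ is a twist of $dr$ if and only if $r'-r$ is regular, that is, if and only if the residues coincide.

It remains to take isomorphisms into account. By \cite[Theorem 3.3]{AMSZ}, an $R$-linear automorphism of $\fg\ot\hA$ is the composite of an element of $\Aut_R(\hA)$ and an $\hA$-linear automorphism. Formula \eqref{eq:symbol} shows that
\[
\bigl(\delta(fa)-f(y)\delta(a)\bigr)\big|_{x=y}=\xi(f)\,[a\ot1,\Omega]\qquad(f\in\hA,\ a\in\fg\ot\hA).
\]
Therefore the first kind of automorphism transports $\xi$ in the natural way. The second kind preserves $\Omega$ and hence fixes $\xi$.
\end{proof}

\section{Realization of the twisting classes}\label{sec:realization}

From now on $X$ is a curve and $\hX=\operatorname{Spf}\hA$. For $(g_2,g_3)\in R^2$ we write $\cE(g_2,g_3)$ for the projective cubic $Y^2=4T^3-g_2T-g_3$ over $R$. It carries the global vector field
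\[
\partial=Y\partial_T+(6T^2-\tfrac12g_2)\partial_Y .
\]
Let $\eta$ be an $R$-linear derivation of $\hA$ whose reduction $\eta_0$ modulo $\hbar$ is non-zero. A \emph{model} of $\eta$ is an open immersion of formal schemes of one of the following two kinds:
\begin{itemize}
\item $\hX\to\bP^1_R$, carrying $\eta$ to a global vector field;
\item $\hX\to\cE(g_2,g_3)$ with $g_2^3-27g_3^2\in R^\times$, carrying $\eta$ to $\partial$.
\end{itemize}
The targets are understood to be $\hbar$-adically completed. By flatness, a morphism from $\hX$ to either of them is an open immersion as soon as its reduction modulo $\hbar$ is one.

We show that vector fields with a model are residues of $r$-matrices. Since the CYBE is homogeneous, the same is then true of $\hbar^k\eta$ for all $k\ge0$.

\subsection{Genus zero}
Put $Z=[\Omega^{12},\Omega^{13}]$. The next lemma is well known when $d$ is a square in $R$. For the other values of $d$ we deform one of the Lagrangian subalgebras that Stolin \cite{St} attaches to Frobenius Lie algebras; compare also the boundary solutions of \cite{GG}.

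\begin{lemma}\label{lem:constant}
For every $d\in R$ there is $\rho\in(\wedge^2\fg)\ot R$ with $\CYB(\rho)=-dZ$.
\end{lemma}

\begin{proof}
If $d$ is a unit, it is a square, and we take a multiple of the skew-symmetric part of the Drinfeld--Jimbo $r$-matrix. Let $d\in\hbar R$. When $\rho$ is viewed as a skew operator on $\fg\ot R$, the equation reads
\[
[\rho a,\rho b]+d[a,b]=\rho\bigl([\rho a,b]+[a,\rho b]\bigr).
\]
Put $R'=R[\varepsilon]/(\varepsilon^2-d)$, and equip $\fg\ot R'$ with the $R$-bilinear form given by the coefficient of $\varepsilon$ in $\kappa$. The equation says that $\{\rho a+\varepsilon a\}$ is a subalgebra. It is thus enough to find an isotropic $R$-subalgebra $W\subset\fg\ot R'$ complementary to $\fg\ot R$.

Let $\fh\oplus\fn$ be a Borel subalgebra and $\mathcal B$ Kostant's cascade of strongly orthogonal positive roots. Let $\fh'$ be the span of their coroots, $\fh''$ its orthogonal complement in $\fh$, and $v=\sum_{\beta\in\mathcal B}e_{-\beta}$. By \cite{Ko}, the functional $\kappa(v,\cdot)\in\fn^*$ has an open orbit under the Borel subgroup, and its stabilizer in $\fn$ is $\bigoplus_{\beta\in\mathcal B}\bC e_\beta$. Counting dimensions, its stabilizer in $\fh\oplus\fn$ is $\fh''\oplus\bigoplus_\beta\bC e_\beta$.

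Put $\ff=\fh'\oplus\fn$. If $z\in\ff$ satisfies $\kappa(v,[z,\ff])=0$, then $z=\sum c_\beta e_\beta$ by the above. Pairing with $\fh'$ gives $c_\beta=0$ for all $\beta$. So the form $\kappa(v,[\cdot,\cdot])$ is non-degenerate on $\ff$. Now define
\[
W=\exp(\varepsilon\ad v)\bigl(\fh'\ot R\ \oplus\ \fh''\ot\varepsilon R\ \oplus\ \fn\ot R'\bigr).
\]
The exponential converges because $\varepsilon^2\in\hbar R$. The space $W$ is an isotropic $R$-subalgebra and a direct summand of rank $\dim\fg$. Modulo $\hbar$ it consists of the elements $z+\varepsilon(z'+[v,z])$ with $z\in\ff$ and $z'\in\fh''\oplus\fn=\ff^\perp$. Such an element lies in $\fg$ only if $[v,z]\in\ff^\perp$, which forces $z=0$ and then $z'=0$. By Nakayama's lemma $W$ is complementary to $\fg\ot R$.
\end{proof}

\begin{proposition}\label{prop:rational}
If $X$ has genus zero, then every $\eta$ with a model is the residue of an $r$-matrix.
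\end{proposition}

\begin{proof}
We may assume that $X\subseteq\bA^1$ and $\eta=(a+bx+cx^2)\partial_x$ with $a,b,c\in R$. Put $D=b^2-4ac$ and
\[
r(x,y)=p(x,y)\,\Omega+\rho,\qquad p(x,y)=\frac{a+\frac12b(x+y)+cxy}{x-y},
\]
where $\CYB(\rho)=-\frac14DZ$. This series is skew-symmetric and has residue $\eta$. The mixed terms in $\CYB(r)$ cancel by the invariance of $\Omega$, so
\[
\CYB(r)=(p_{12}p_{13}-p_{12}p_{23}+p_{13}p_{23})Z+\CYB(\rho),\qquad p_{ij}=p(x_i,x_j).
\]
The expression in parentheses equals $D/4$. Indeed, this is a polynomial identity in $a,b,c$ that is invariant under M\"obius transformations. For $a=c=0$ it is the addition formula of the hyperbolic cotangent.
\end{proof}

\subsection{Genus one}
Here we use the geometric construction of Belavin's $r$-matrix (see \cite{Ch,BG}), carried out over $R$.

\begin{proposition}\label{prop:elliptic}
If $X$ has genus one and $\fg=\fsl_n$, then every $\eta$ with a model is the residue of an $r$-matrix.
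\end{proposition}

\begin{proof}
Let $\hX\to\cE$ be the model. The group $\cE[n]$ is constant, isomorphic to $(\mathbb Z/n)^2$. Embed it into $\mathrm{PGL}_n(\bC)$ by the clock and shift matrices. The covering $[n]\colon\cE\to\cE$ then induces a $\mathrm{PGL}_n$-torsor on $\cE$.

Its adjoint bundle $\cA$ is a sum of line bundles that are non-trivial of degree zero on both fibres of $\cE$. Hence $\cA$ has no cohomology. By the K\"unneth formula, $\cA\boxtimes\cA$ has a unique section $r$ with a simple pole on the diagonal and residue $\Omega\ot\partial$. By uniqueness $r$ is skew-symmetric. The poles of $\CYB(r)$ along the three diagonals cancel because $\Omega$ is invariant. So $\CYB(r)$ is a global section of $\cA^{\boxtimes3}$ and therefore zero.

The torsor is trivial on $X$. Indeed, it comes from a vector bundle by Tsen's theorem. On an affine curve this bundle is determined by its rank and determinant, and $\operatorname{Pic}X$ is divisible. A trivialization lifts to $\hX$ by smoothness, and it turns $r$ into an $r$-matrix on $X$ with residue $\eta$.
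\end{proof}

\section{Classification of twisting classes}\label{sec:classification}

The following converse to Propositions \ref{prop:rational} and \ref{prop:elliptic} is proved in Section \ref{sec:proof}.

\begin{theorem}\label{thm:extension}
Let $r$ be an $r$-matrix on a curve $X$ with residue $\hbar^k\eta$, where $\eta_0\ne0$. Then $\eta$ has a model. In particular, $X$ has genus zero or one. If the genus is one, then $\fg\cong\fsl_n$ for some $n$.
\end{theorem}

It remains to decide when two vector fields with a model are conjugate. Let $G\subset\Aut_R(\hA)$ be the group of automorphisms that reduce to the identity modulo $\hbar$, so that $\Aut_R(\hA)=\Aut(X)\ltimes G$.

We write $\wp(u;g_2,g_3)\in\mathbb Q[g_2,g_3](\!(u)\!)$ for the Weierstrass series
\[
u^{-2}+\tfrac1{20}g_2u^2+\tfrac1{28}g_3u^4+\cdots .
\]
If $\eta_0(p)\ne0$ and $z$ is a local coordinate at $p\in X$, there is a unique $u\in zR[\![z]\!]$ with $\eta(u)=1$. It satisfies $R[\![u]\!]=R[\![z]\!]$, and we call it the \emph{normalized coordinate} at $p$. We denote by $u,v$ its two copies at $(p,p)\in X\times X$.

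\begin{lemma}\label{lem:orbits}
The $G$-orbits of vector fields $\eta$ with a model are in bijection with the pairs $(\eta_0,\mu)$ for which $(0,\eta_0,\mu)$ is a type. The bijection is $\Aut(X)$-equivariant.
\end{lemma}

\begin{proof}
\emph{Genus zero.} Choose a coordinate $x$ with $X\subseteq\bA^1$. After a constant M\"obius transformation, a model is given by a function $\tilde x\equiv x$ modulo $\hbar$, and $x\mapsto\tilde x$ defines an element of $G$. So each orbit contains a field $\eta=s(x)\partial_x$ with $s=a+bx+cx^2\in R[x]$. Put $D=b^2-4ac$.

Every lift $D$ of $\mu(\eta_0)$ occurs, because the discriminant is a submersion away from $0$. Two fields with the same $\eta_0$ and $D$ are elements of $\fsl_2(R)$ with the same reduction, the same characteristic polynomial and a common cyclic vector. They are therefore conjugate by a M\"obius transformation in $G$. We now determine when $D$ is an invariant of the orbit.
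\begin{itemize}
\item Suppose that $\eta_0$ has a zero in $X$. Let $I=(s)\subset\hA$ be the ideal of zeros of $\eta$. Then $\eta$ acts on $I/I^2$ as multiplication by $s'$, and $(s')^2\equiv D$ modulo $I$. The ring $\hA/I$ is non-zero and has no $\hbar$-torsion, so $D$ is an invariant.
\item Suppose that $\eta_0$ has two simple zeros outside $X$. The residues of the form $dx/s$ at these punctures, taken coefficientwise in $\hbar$, are $\pm D^{-1/2}$. Elements of $G$ are exponentials of vector fields and act trivially on $H^1_{\mathrm{dR}}(X)\hh$. So $D$ is an invariant.
\item Suppose that $\eta_0$ has a double zero outside $X$. Place it at $\infty$, so that $s$ reduces to a constant $s_0$. Then $\tilde x=s_0\int_0^x dx/s$ lies in $\bC[x]\hh$, and $\eta=s_0\partial_{\tilde x}$. So there is a single orbit, and it contains a field with $D=0$.
\end{itemize}
In each case we put $\mu=D$, choosing $D=0$ in the last one.

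\emph{Genus one.} We put $\mu=(g_2,g_3)$ for a model $\iota\colon\hX\to\cE(g_2,g_3)$. Every lift of $\mu(\eta_0)$ occurs, since deformations of a smooth affine curve are trivial. Let two fields with the same $\eta_0$ have models $\iota,\iota'$ in the same cubic. The reductions of $\iota$ and $\iota'$ differ by a translation, which lifts to $R$. After removing it, $\iota^{-1}\iota'\in G$ conjugates one field to the other.

Finally, suppose that one field $\eta$ has models $\iota,\iota'$ with $\mu\ne\mu'$. The functions $T(\iota x-\iota y)$ and $T(\iota'x-\iota'y)$ lie in $\cO_2\hh$. In the normalized coordinate at a point $p$ they expand as $\wp(u-v;\mu)$ and $\wp(u-v;\mu')$. Let $\chi\ne0$ be the lowest coefficient in $\hbar$ of their difference. Then $\chi$ is regular on $X\times X$, vanishes at $(p,p)$, and is invariant under simultaneous translations. So it is pulled back along the subtraction map $X\times X\to\oX$. This map is smooth and surjective. Hence $\chi$ comes from a regular function on $\oX$ and is zero, a contradiction.
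\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
If $\dim X\ge2$, all residues vanish, and Theorem \ref{thm:A} applies. Let $X$ be a curve. By Theorem \ref{thm:extension} and Propositions \ref{prop:rational} and \ref{prop:elliptic}, non-zero residues exist exactly in the two cases named in the theorem. In these cases they are the fields $\hbar^k\eta$ such that $\eta$ has a model. The integer $k$ is invariant under $\Aut_R(\hA)$. Now combine Theorem \ref{thm:A} with Lemma \ref{lem:orbits}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
An affine change of $x$ brings $\eta_0$ to exactly one of the forms $\partial_x$, $\lambda_0x\partial_x$ with $\lambda_0\ne0$, and $(x^2-d_0)\partial_x$. In the first case the double zero lies at $\infty$, so $\mu=0$. In the second case $\mu$ is the square of a unique lift of $\lambda_0$. In the third case $\mu=4d$ for a lift $d$ of $d_0$. This gives the list.

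For the Yangian with parameter $\hbar^{k+1}$, the lowest term of $\Delta-\Delta^{\mathrm{op}}$ is a non-zero multiple of $\hbar^{k+1}d(\Omega/(x-y))$. By Theorem \ref{thm:EK}(1), its type has first entry $k$ and a constant $\eta_0$. There is only one orbit of such types. The same argument applies, with $k=0$, to any quantization of the Yangian Lie bialgebra.
\end{proof}

\begin{remark}
A Lie bialgebra structure on $\fg\ot A$ over $\bC$ is the special case of an $r$-matrix independent of $\hbar$. So its residue is zero or extends to a global vector field on $\oX$, with $\fg\cong\fsl_n$ in genus one. For $X=\bA^1$ this is due to \cite{MSZ}. A rational-trigonometric deformation of $U(\fg[x])$ is described in \cite{To}; Corollary \ref{cor:C} contains it, as it does every other deformation.
\end{remark}

\section{Algebro-geometric proof of the classification}\label{sec:proof}

We now prove Theorem \ref{thm:extension}.

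\subsection{Geometrization}
In this subsection $F$ is an algebraically closed field of characteristic $0$ and $\fg$ is a simple Lie algebra over $F$. Let
\[
r(u,v)=\frac{\Omega}{u-v}+t(u,v),\qquad t\in(\fg\ot\fg)[\![u,v]\!],
\]
be a skew-symmetric solution of the CYBE. Expand it in powers of $v$, and let $W\subset\fg(\!(u)\!)$ be the span of the first tensor components of the coefficients. We use the following facts from \cite[Sections 5.2, 7.1, 8.3, 8.4 and 8.6]{AMSZ} and \cite{Ab}.
\begin{enumerate}
\item $W$ is a subalgebra complementary to $\fg[\![u]\!]$, and $W=W^\perp$ for the form $\res\kappa(a,b)\,du$.
\item Let $N$ be the integral closure of the algebra of multipliers
\[
M=\{f\in F(\!(u)\!)\mid fW\subseteq W\}.
\]
There are a smooth projective curve $C$, a point $o\in C$ and an isomorphism $\widehat\cO_{C,o}\cong F[\![u]\!]$ such that $N=\cO(C\setminus\{o\})$. Moreover, $\kappa(W,W)\subseteq N$.
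\item If $F=\bC$ and $C$ has genus one, then $r$ is equivalent to an elliptic solution. In that case $\fg\cong\fsl_n$ by \cite{BD}.
\end{enumerate}

\begin{proposition}\label{prop:weierstrass}
There are $g_2,g_3,c\in F$ such that
\[
\frac1{\dim\fg}\,(\kappa\ot\kappa)\bigl(r(u,v),r(u,v)\bigr)=\wp(u-v;g_2,g_3)+c .
\]
If $g_2^3\ne27g_3^2$, then $C$ has genus one.
\end{proposition}

\begin{proof}
Let $h\,du$ be a regular form on $C\setminus\{o\}$. By (2) and the residue theorem, $\res h\,\kappa(a,b)\,du=0$ for all $a,b\in W$. So $hW\subseteq W^\perp=W$, and $h\in N$. In particular $N$ is stable under $d/du$. Since $N\cap F[\![u]\!]=F$, every global form on $C$ is a multiple of $du$.

If $C$ has positive genus, it follows that the genus is one and that $du$ is a global form. Then $N$ contains a Weierstrass series $\wp(u)$. If $C$ has genus zero, then $N=F[s]$ with $s\in u^{-1}+uF[\![u]\!]$. From $s'\in N$ we get $s'=3e-s^2$ for some $e\in F$. The element $\wp=s^2-2e\in N$ satisfies $(\wp')^2=4(\wp-e)^2(\wp+2e)$. So it is a Weierstrass series with vanishing discriminant.

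Denote the left-hand side of the asserted identity by $f$. It is symmetric in $u$ and $v$. The series $(\kappa\ot\kappa)(\Omega,t)$ is antisymmetric and hence divisible by $u-v$. Therefore $f-\wp(u-v)\in F[\![u,v]\!]$.

The coefficients of $f$ as a series in $v$ lie in $N$ by (2). Those of $\wp(u-v)$ are multiples of derivatives of $\wp$, so they lie in $N$ too. Hence the coefficients of $f-\wp(u-v)$ lie in $N\cap F[\![u]\!]=F$. The difference is thus independent of $u$, and by symmetry it is constant.
\end{proof}

\subsection{Integrality}
We return to an $r$-matrix $r$ on $X$ with residue $\hbar^k\eta$. Put $K=\bC(\!(\hbar)\!)$. Choose $p\in X$ with $\eta_0(p)\ne0$, and let $u$ be the normalized coordinate at $p$. Expansion at $(p,p)$ defines a map
\[
\cO_2\hh\to(u-v)^{-2}R[\![u,v]\!].
\]
It is injective, and so is its reduction modulo $\hbar$.

\begin{lemma}\label{lem:integral}
There are $g_2,g_3\in R$ and $\varphi\in\cO_2\hh$ such that $\varphi$ expands as $\wp(u-v;g_2,g_3)$. If $g_2^3\ne27g_3^2$, then $\fg\cong\fsl_n$ for some $n$.
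\end{lemma}

\begin{proof}
The expansion of $\hbar^{-k}r$ has the form $\Omega/(u-v)+t$, where $t$ has coefficients in $K$. Apply Proposition \ref{prop:weierstrass} over an algebraic closure $F$ of $K$. The constants $g_2,g_3,c$ can be read off from the coefficients, so they lie in $K$. The field $F$ is abstractly isomorphic to $\bC$, so the last assertion follows from fact (3). Put
\[
\varphi=\frac{\hbar^{-2k}}{\dim\fg}\,(\kappa\ot\kappa)(r,r)-c .
\]
It expands as $\wp(u-v;g_2,g_3)$, and $\hbar^l\varphi\in\cO_2\hh$ for some $l$. Write
\[
\wp(u;g_2,g_3)=u^{-2}+\sum_{n\ge2}c_n(g_2,g_3)\,u^{2n-2}.
\]
Then $\val c_n(g_2,g_3)\ge-l$ for all $n$, where $\val$ is the $\hbar$-adic valuation.

Suppose that $m=\min(\frac12\val g_2,\frac13\val g_3)$ is negative. Let $\gamma_2$ and $\gamma_3$ be the coefficients of $\hbar^{2m}$ in $g_2$ and of $\hbar^{3m}$ in $g_3$; they are not both zero. The polynomial $c_n$ is homogeneous of degree $n$ for the weights $2$ and $3$. So $\val c_n(g_2,g_3)=nm$ whenever $c_n(\gamma_2,\gamma_3)\ne0$. This happens for infinitely many $n$, because a Laurent polynomial of positive degree cannot satisfy $\wp''=6\wp^2-\gamma_2/2$. We have reached a contradiction, so $g_2,g_3\in R$.

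The expansion of $\varphi$ now has coefficients in $R$. Since expansion is injective modulo $\hbar$, we conclude that $\varphi\in\cO_2\hh$.
\end{proof}

\subsection{The map to a cubic}
Put $\psi=\varphi(\cdot,p)\in\cO(X\setminus\{p\})\hh$ and $P(T)=4T^3-g_2T-g_3$. The expansion of $\psi$ is $\wp(u)$, so
\begin{equation}\label{eq:ode}
(\eta\psi)^2=P(\psi),\qquad \eta^2\psi=\tfrac12P'(\psi).
\end{equation}
Let $\cE=\cE(g_2,g_3)$, and let $E_0$ be its special fibre. If $z$ is a local coordinate at $p$, then $z^3\psi$ is regular and $z^3\eta\psi$ is invertible near $p$. Therefore $(\psi:\eta\psi:1)$ defines a morphism $\pi\colon\hX\to\cE$, and by \eqref{eq:ode} it carries $\eta$ to $\partial$. Let $\pi_0\colon X\to E_0$ be its reduction.

\begin{lemma}\label{lem:birational}
The map $\pi_0$ is birational.
\end{lemma}

\begin{proof}
The smooth locus of $E_0$ is a group. The reduction of $\varphi$ equals the rational function $T(\pi_0x-\pi_0y)$, because the two have the same expansion at $(p,p)$. If $\pi_0$ had degree greater than one, the pairs $x\ne y$ with $\pi_0x=\pi_0y$ in the smooth locus would contain a curve in $X\times X$. The function would have a pole along this curve. But elements of $\cO_2$ are regular off the diagonal.
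\end{proof}

Thus $\oX$ is the normalization of $E_0$. There are three cases.

\subsection{Genus one}
If $E_0$ is smooth, then $\pi_0$ is an open immersion, and $\pi$ is a model of $\eta$. The discriminant $g_2^3-27g_3^2$ is a unit, so $\fg\cong\fsl_n$ by Lemma \ref{lem:integral}.

\subsection{Genus zero, $\eta_0$ without zeros on $X$}\label{subsec:nozeros}
Now let $E_0$ be singular. The lift of $\partial$ to the normalization vanishes at the points above the singularity. So $\pi_0$ is an open immersion into the smooth locus $S$ of $E_0$, which is $\bA^1$ or $\bC^\times$.

The open formal subscheme of $\cE$ supported on $S$ is smooth and affine, hence isomorphic to $\operatorname{Spf}\cO(S)\hh$. On it $\partial$ has no zeros. Let $\omega$ be the dual form. For the standard coordinate $w$ on $S$, the form $\omega$ reduces to a non-zero multiple of $dw$, respectively of $dw/w$. We have $H^1_{\mathrm{dR}}(\bA^1)=0$, and $H^1_{\mathrm{dR}}(\bC^\times)$ is spanned by $dw/w$. Hence
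\[
\omega=\lambda^{-1}(dw+\hbar\,dh),\qquad\text{respectively}\qquad \omega=\lambda^{-1}\Bigl(\frac{dw}{w}+\hbar\,dh\Bigr),
\]
with $\lambda\in R^\times$ and $h\in\cO(S)\hh$. In the coordinate $\tilde w=w+\hbar h$, respectively $\tilde w=we^{\hbar h}$, the field $\partial$ equals $\lambda\partial_{\tilde w}$, respectively $\lambda\tilde w\partial_{\tilde w}$. So $\tilde w\circ\pi\colon\hX\to\bP^1_R$ is a model of $\eta$.

\subsection{Genus zero, $\eta_0$ with a zero on $X$}
Let $q\in X$ be a zero of $\eta_0$. Choose an affine neighbourhood $U\subseteq X\setminus\{p\}$ of $q$ with an \'etale coordinate $z$, and put
\[
B=\cO(U)\hh/(\eta(z)).
\]
This ring is non-zero, because $\eta_0(z)$ is not a unit. It has no $\hbar$-torsion, because $\eta_0(z)\ne0$. So $R\to B$ is injective.

The elements $\eta\psi$ and $\eta^2\psi$ vanish in $B$. By \eqref{eq:ode}, $\psi$ is a common root of $P$ and $P'$ in $B$. Hence the discriminant of $P$ vanishes in $B$, and therefore in $R$. It follows that $P=4(T-e)^2(T+2e)$ for some $e\in R$. Put
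\[
w=\frac{\eta\psi}{2(\psi-e)} .
\]
Then $w^2=\psi+2e$. The ring $\cO(X\setminus\{p\})\hh$ is a regular domain, hence normal, so it contains $w$. Near $p$ the function $1/w=2(\psi-e)/\eta\psi$ is regular. Thus $w$ is a morphism $\hX\to\bP^1_R$.

The map $\pi_0$ factors through the reduction of $w$. By Lemma \ref{lem:birational} this reduction is birational, and so it is an open immersion. Finally, $2w\,\eta(w)=\eta\psi=2w(\psi-e)$ gives
\[
\eta(w)=w^2-3e .
\]
So $w$ is a model of $\eta$. This completes the proof of Theorem \ref{thm:extension}. \qed

\begin{remark}
In Section \ref{subsec:nozeros} the generic fibre of $\cE$ may be smooth, for instance a Tate curve. So an $r$-matrix on a rational curve can be elliptic over $\bC(\!(\hbar)\!)$. Our result says that such $r$-matrices give no new twisting classes. For the Tate curve this agrees with the explicit twists of \cite{Fr,JKOS}, which produce elliptic quantum groups from quantum affine algebras.
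\end{remark}

\begin{thebibliography}{99}

\bibitem{Ab} R. Abedin, \emph{Geometrization of solutions of the generalized classical Yang--Baxter equation and a new proof of the Belavin--Drinfeld trichotomy}, arXiv:2107.10722.

\bibitem{AM} R. Abedin, S. Maximov, \emph{Classification of classical twists of the standard Lie bialgebra structure on a loop algebra}, arXiv:2012.05679.

\bibitem{AMS} R. Abedin, S. Maximov, A. Stolin, \emph{Topological Manin pairs and $(n,s)$-type series}, Lett. Math. Phys. 113 (2023).

\bibitem{AMSZ} R. Abedin, S. Maximov, A. Stolin, E. Zelmanov, \emph{Topological Lie bialgebra structures and their classification over $\fg[\![x]\!]$}, arXiv:2203.01105.

\bibitem{ABG} B. Allison, G. Benkart, Y. Gao, \emph{Central extensions of Lie algebras graded by finite root systems}, Math. Ann. 316 (2000).

\bibitem{BD} A. Belavin, V. Drinfeld, \emph{Solutions of the classical Yang--Baxter equation for simple Lie algebras}, Funct. Anal. Appl. 16 (1982).

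\bibitem{BM} S. Berman, R. Moody, \emph{Lie algebras graded by finite root systems and the intersection matrix algebras of Slodowy}, Invent. Math. 108 (1992).

\bibitem{BG} I. Burban, L. Galinat, \emph{Torsion free sheaves on Weierstrass cubic curves and the classical Yang--Baxter equation}, Comm. Math. Phys. 364 (2018).

\bibitem{Ch} I. Cherednik, \emph{Definition of $\tau$-functions for generalized affine Lie algebras}, Funct. Anal. Appl. 17 (1983).

\bibitem{Dr85} V. Drinfeld, \emph{Hopf algebras and the quantum Yang--Baxter equation}, Soviet Math. Dokl. 32 (1985).

\bibitem{Dr89} V. Drinfeld, \emph{Quasi-Hopf algebras}, Leningrad Math. J. 1 (1990).

\bibitem{EH} B. Enriquez, G. Halbout, \emph{Quantization of coboundary Lie bialgebras}, Ann. of Math. 171 (2010).

\bibitem{ER} B. Enriquez, V. Rubtsov, \emph{Quasi-Hopf algebras associated with $\fsl_2$ and complex curves}, Israel J. Math. 112 (1999).

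\bibitem{EK} P. Etingof, D. Kazhdan, \emph{Quantization of Lie bialgebras, II}, Selecta Math. 4 (1998).

\bibitem{Fr} C. Fr\o nsdal, \emph{Quasi-Hopf deformations of quantum groups}, Lett. Math. Phys. 40 (1997).

\bibitem{GG} M. Gerstenhaber, A. Giaquinto, \emph{Boundary solutions of the classical Yang--Baxter equation}, Lett. Math. Phys. 40 (1997).

\bibitem{JKOS} M. Jimbo, H. Konno, S. Odake, J. Shiraishi, \emph{Quasi-Hopf twistors for elliptic quantum groups}, Transform. Groups 4 (1999).

\bibitem{KKPS} B. Kadets, E. Karolinsky, I. Pop, A. Stolin, \emph{Classification of quantum groups and Belavin--Drinfeld cohomologies}, Comm. Math. Phys. 344 (2016).

\bibitem{Ko} B. Kostant, \emph{The cascade of orthogonal roots and the coadjoint structure of the nilradical of a Borel subgroup of a semisimple Lie group}, Mosc. Math. J. 12 (2012).

\bibitem{LR} P. Lecomte, C. Roger, \emph{Rigidity of current Lie algebras of complex simple type}, J. London Math. Soc. 37 (1988).

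\bibitem{MSZ} F. Montaner, A. Stolin, E. Zelmanov, \emph{Classification of Lie bialgebras over current algebras}, Selecta Math. 16 (2010); arXiv:1001.4824.

\bibitem{St} A. Stolin, \emph{On rational solutions of Yang--Baxter equation for $\fsl(n)$}, Math. Scand. 69 (1991).

\bibitem{To} V. Tolstoy, \emph{From quantum affine Kac--Moody algebras to Drinfeldians and Yangians}, arXiv:math/0212370.

\end{thebibliography}

\end{document}
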